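\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bd}{\partial}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Int}{Int}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1}\quad\textsl{#2}\par\nopagebreak\smallskip\noindent\ignorespaces}

\title{Families of finite group actions on the three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
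\maketitle

\begin{abstract}
We show that the space of all orientation-preserving actions of a finite group on the three-sphere by homeomorphisms, wild actions included, has the weak homotopy type of the space of orthogonal actions. The proof cuts a neighbourhood of the singular set along incompressible surfaces which vary continuously with the action.
\end{abstract}

\section{Introduction}

\subsection{Background}

We prove that finite group actions on the three-sphere can be deformed to orthogonal ones in families, with no assumption that they are free or smooth. Before stating the results and sketching the argument, we recall what is known.

An action of a finite group on $S^3$ is \textsl{standard} if it is conjugate to an orthogonal action. Livesay \cite{livesay} showed that free involutions are standard, and Maher and Rubinstein \cite{mr} used sweepouts to do the same for free actions of $\Z_3$. Perelman's work \cite{perelman} extends this to all free actions, and by Dinkelbach and Leeb \cite{dl} every smooth action of a finite group is standard.

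For actions by homeomorphisms this is false. Bing \cite{bing} constructed periodic maps of every period whose fixed sets are wild. The analytic regularity of wild actions is studied in \cite{fs,grillet,op}. With no regularity assumption, Pardon \cite{pardon} showed that every finite group action on a $3$-manifold is a uniform limit of smooth actions. Much less has been proved about the space of all actions. Table 1 summarises these results.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
Actions & Conclusion & Reference\\ \hline
Free, $\Z_2$ on $S^3$ & standard & Livesay \cite{livesay}\\
Free, $\Z_3$ on $S^3$ & standard & Maher, Rubinstein \cite{mr}\\
Free, any finite group on $S^3$ & standard & Perelman \cite{perelman}\\
Smooth, any finite group on $S^3$ & standard & Dinkelbach, Leeb \cite{dl}\\
Continuous, on a $3$-manifold & limits of smooth actions & Pardon \cite{pardon}\\
Continuous, reflections of $S^3$ & space is locally path connected & Craggs \cite{craggs}\\
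Continuous and free & space is locally contractible & Edmonds \cite{edmonds}
\end{tabular}
\caption{Earlier results}
\end{table}

By Palais \cite{palais}, smooth actions which are joined by a path of smooth actions are conjugate. So deformation is the natural substitute for conjugacy once wild actions are allowed. Give groups of homeomorphisms the uniform topology, and groups of diffeomorphisms the $C^\infty$ topology. A superscript $+$ means orientation preserving.

\begin{theorem}\label{thm:sphere}
For every finite group $G$, the inclusion
\[ \Hom(G,SO(4))\longrightarrow \Hom(G,\Homeo^+(S^3)) \]
is a weak homotopy equivalence.
\end{theorem}

For the group considered in \cite{mr} this reads as follows.

\begin{corollary}\label{cor:three}
The space of all homeomorphisms of $S^3$ of period three is weakly homotopy equivalent to $S^2\sqcup S^2\sqcup(S^2\times S^2)$. The two copies of $S^2$ are the free orthogonal maps, and $S^2\times S^2$ is the space of rotations through $2\pi/3$ about great circles.
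\end{corollary}

The main work goes into a theorem about arbitrary closed $3$-manifolds, which extends Pardon's approximation theorem from one action to families.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected oriented $3$-manifold and $G$ a finite group. Then
\[ \Hom(G,\Diff^+(M))\longrightarrow \Hom(G,\Homeo^+(M)) \]
is a weak homotopy equivalence. Every family of actions over a compact polyhedron is a uniform limit of families of smooth actions. If it is already a family of smooth actions over a subpolyhedron, then it need not be changed there.
\end{theorem}

We use the results of \cite{dl,pardon,perelman}, and do not give new proofs of them. There are two respects in which the theorems fall short. We do not treat actions which reverse orientation. We also obtain only weak equivalences, as we do not show that the space of actions has the homotopy type of a CW complex.

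\subsection{Outline}

Fix an action $\alpha$, which may be wild. We show that a sphere of smooth actions which is uniformly very close to $\alpha$ can be contracted through smooth actions close to $\alpha$. Theorem \ref{thm:main} follows formally. This is the scheme by which Cerf \cite{cerf} compared diffeomorphisms with homeomorphisms.

The difficulty is that the singular set $Y$ of $\alpha$ need not have a tubular neighbourhood, and the singular sets of nearby smooth actions have unbounded complexity. We make no attempt to match up these singular sets. Instead we deform the family until its members agree with each other outside finitely many disjoint small pieces. The topology of the pieces is not controlled, but each of them lies in a small invariant ball, and the space of actions on a ball with given boundary values is weakly contractible. The balls for different pieces may overlap. This does no harm, since the homotopy groups of a product are generated by those of the factors, so the pieces can be treated one at a time.

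\subsection{Walls}

To obtain the pieces, we first make the family agree with $\alpha$ outside a thin neighbourhood $N$ of $Y$. As $Y$ has dimension at most one, $N$ can be cut into small pieces by an incompressible surface with small components, which we call a \textsl{wall}. The idea of cutting in this way is Pardon's \cite{pardon}. We show that for each smooth action near $\alpha$ the space of invariant walls is weakly contractible. This combines the least area methods of Meeks and Scott \cite{ms} with Hatcher's theorem on spaces of incompressible surfaces \cite{hatcher76}. Invariant walls can then be chosen continuously, and moved to a fixed position.

Section \ref{sec:reduction} proves the theorems from four lemmas, and each of the remaining sections proves one of these lemmas.

\section{Preliminary definitions}

\subsection{Spaces of actions}

Throughout, $G$ is a finite group and $M$ is a closed connected oriented Riemannian $3$-manifold.

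\begin{definition}\textsl{Actions.}
An \textsl{action} is a homomorphism $\alpha\colon G\to\Homeo^+(M)$, written $g\mapsto\alpha_g$. The space $\A$ of actions has the metric $d(\alpha,\beta)=\max_{g,x}d(\alpha_gx,\beta_gx)$. We write $\Sm$ for the space of smooth actions, with the $C^\infty$ topology.
\end{definition}

By Newman's theorem \cite[III.9]{bredon}, actions which are close enough have the same kernel. In local questions we may therefore assume that all actions are effective.

\begin{definition}\textsl{Singular set.}
The \textsl{singular set} of an effective action is the set of points with non-trivial stabiliser.
\end{definition}

By Smith theory this is a compact set of dimension at most one, see \cite[Section 1]{pardon}. For a smooth action it is a union of vertices, edges and circles, where the vertices are the points with non-cyclic stabiliser.

\begin{definition}\textsl{Families.}
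A \textsl{family} is a continuous map from a compact polyhedron. Families of smooth objects are continuous in the $C^\infty$ topology. A condition holds \textsl{near} a closed set if it holds on a neighbourhood, which for a family must be independent of the parameter.
\end{definition}

Spaces of smooth objects prescribed near a closed set have the direct limit topology. Prescribing objects near a boundary, or only on it, gives the same weak homotopy type, by the usual collar arguments. We write $\Diff_\bd(W)$ for the diffeomorphisms of $W$ which are the identity near $\bd W$, and $\Homeo_\bd(W)$ for the homeomorphisms which are the identity on $\bd W$. Weakly contractible spaces are non-empty. A two-sided surface with no sphere components is \textsl{incompressible} if each component is $\pi_1$-injective.

\begin{definition}\textsl{Small sets.}
Choose $r_0$ so that all metric balls of radius at most $10r_0$ are convex coordinate balls. Given $\alpha$, choose $r<r_0$ so that every action within $r$ of $\alpha$ takes sets of diameter less than $r$ to sets of diameter less than $r_0$. A set is \textsl{small} if its diameter is less than $r$.
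\end{definition}

When working near $\alpha$ we tacitly take all constants much less than $r$. A closed connected surface $S$ of diameter less than $r_0$ bounds a unique compact region $R(S)$ of diameter less than $r_0$. The distance from a nearby point has no local maximum in the interior of $R(S)$. Hence adding $R(S)$ to a small set containing $S$ does not increase its diameter. If $S$ is small and $d(\alpha,\beta)<r$, then $\beta_gR(S)=R(\beta_gS)$.

\subsection{Local connectedness}

\begin{definition}\textsl{Locally connected in a space.}
Let $i\colon X\to Z$ be a continuous injection into a metric space. We say $X$ is \textsl{locally connected in $Z$ at $z$} if for every $k\geqslant0$ and $\e>0$ there is $\delta>0$ with the following property. Every map $S^k\to X$ with image within $\delta$ of $z$ extends to a map $D^{k+1}\to X$ with image within $\e$ of $z$.
\end{definition}

\begin{lemma}\label{lem:formal}
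Suppose that $X$ is dense in $Z$, and locally connected in $Z$ at every point.
\begin{enumerate}
\item Given a family $f\colon K\to Z$ and $\e>0$, there is $\delta>0$ such that every map from a subpolyhedron of $K$ to $X$ which is within $\delta$ of $f$ extends to a map $K\to X$ within $\e$ of $f$.
\item The map $i$ is a weak homotopy equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness, the constants in the definition can be chosen uniformly over $f(K)$. Choose them successively, from dimension $\dim K$ down to zero. Then triangulate $K$ finely and extend over the skeleta, using density for the vertices. This proves (1).

For (2), suppose that $f\colon D^n\to Z$ restricts to a continuous map $\bd D^n\to X$. By (1) there are maps $f_j\colon D^n\to X$ with these boundary values which converge uniformly to $f$. Apply (1) to $D^n\times[0,1]$. After passing to a subsequence, it joins $f_j$ to $f_{j+1}$ in $X$, relative to $\bd D^n$, by a homotopy within $1/j$ of $f$. The concatenation of these homotopies is a homotopy in $Z$ from $f_1$ to $f$, relative to $\bd D^n$.
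\end{proof}

\subsection{Results we shall use}

In (Q8)--(Q11), group actions are smooth actions of finite groups.

\begin{description}
\item[(Q1)] Every topological $3$-manifold has a smooth structure. A homeomorphism of smooth $3$-manifolds is a limit of diffeomorphisms in the fine $C^0$ topology. If it is a diffeomorphism near a closed set, it need not be changed near that set \cite{moise,munkres}.

\item[(Q2)] A continuous action of a finite group on a $3$-manifold, not necessarily compact, is a limit of smooth actions in the fine $C^0$ topology. If it is smooth near a closed invariant set, it need not be changed near that set \cite[Theorem 1.1]{pardon}.

\item[(Q3)] A smooth action of a finite group on $S^3$ is smoothly conjugate to an orthogonal action \cite[Theorem E]{dl}. The same follows for the closed $3$-ball, by capping off with a round ball.

\item[(Q4)] Two sufficiently $C^1$-close smooth actions on a compact manifold are conjugate by a diffeomorphism which depends continuously on them, and which is the identity on any invariant set where they agree \cite{palais}, \cite[Section 2.3]{pardon}. So conjugacy classes are open, orbit maps are fibrations, and deformations of families of smooth actions are induced by families of isotopies.

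\item[(Q5)] Let $A$ be a compact subset of an open set $U\subset M$. An embedding $U\to M$ close to the inclusion agrees on $A$ with a homeomorphism of $M$ close to the identity, which depends continuously on the embedding \cite[Theorem 5.1]{ek}.

\item[(Q6)] The inclusion $O(4)\to\Diff(S^3)$ is a homotopy equivalence \cite{hatcher83}. Let $W$ be a compact connected orientable irreducible $3$-manifold with non-empty boundary. The components of $\Diff_\bd(W)$ are weakly contractible, and there is only one if $W$ is a ball or a handlebody. If $F\subset W$ is an incompressible surface with no closed components, then the space of surfaces isotopic to $F$ relative to $\bd F$ is weakly contractible \cite{hatcher76}. (The case of disconnected $F$ follows by cutting along one component at a time.)

\item[(Q7)] For a compact $3$-manifold $W$, the group $\Diff_\bd(W)$ is dense in $\Homeo_\bd(W)$, and locally connected in it at every point. Cerf \cite{cerf} deduced this from the Smale conjecture, which was proved in \cite{hatcher83}.

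\item[(Q8)] Let a group act on a compact orientable $3$-manifold $W$ containing no projective plane. There is an invariant finite set of disjoint spheres which generates $\pi_2$ of each component as a $\pi_1$-module. An invariant compact subsurface of $\bd W$ which is not $\pi_1$-injective has a compressing disc which is equal to or disjoint from each of its translates \cite{my,jr}.

\item[(Q9)] Let $W$ be a compact orientable irreducible Riemannian $3$-manifold with strictly convex boundary. A connected incompressible surface with non-empty boundary has a least area representative in its isotopy class relative to the boundary. Suppose two such representatives have equal or disjoint boundaries, and can be isotoped relative to the boundary to have disjoint interiors. Then they coincide or have disjoint interiors \cite[Sections 6 and 7]{fhs}, \cite[Section 6]{hs}.

\item[(Q10)] A \textsl{product region} is an embedded copy of $A\times[0,1]$ with $\bd A\times[0,1]$ collapsed to $\bd A$, where $A$ is a compact connected surface with non-empty boundary. Suppose two connected incompressible surfaces in an orientable irreducible $3$-manifold have the same non-empty boundary and are homotopic relative to it. Then they are isotopic relative to it, and if they are transverse there is a product region with one face in each. A connected incompressible surface in a product region, with boundary in one face, cuts off a smaller product region \cite[3.2, 5.4, 5.5]{wald}. An action on a product region which preserves each face preserves some product structure \cite[Theorem 8.1]{ms}.

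\item[(Q11)] Let $\gamma$ be an action on a compact surface $F$ with no closed components. Consider the smooth actions $\beta$ which equal $\gamma$ near $\bd F$, and for which each $\beta_g$ is homotopic to $\gamma_g$ relative to $\bd F$. They form a weakly contractible space. This is the relative Nielsen realisation theorem of \cite[Section 2.4]{pardon}, combined with the contractibility of the components of $\Diff_\bd(F)$ \cite{es}.
\end{description}

\subsection{Diffeomorphisms near the singular set}

Let $\Sigma$ be the singular set of a smooth effective orientation-preserving action on a compact $3$-manifold. Choose linear coordinates about each vertex, and linear tube coordinates about each edge and circle. We consider equivariant orientation-preserving diffeomorphisms which are the identity near the boundary, and which preserve each edge and circle of $\Sigma$ with its orientation.

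\begin{definition}\textsl{Rigid.}
Such a diffeomorphism is \textsl{rigid} if it is the identity near the vertices and edges, and near each circle it acts on the tube $S^1\times D^2$ by a rotation of each factor.
\end{definition}

\begin{lemma}\label{lem:rigid}
Such a diffeomorphism has an integer \textsl{twist} along each edge and circle, and the twists are unchanged by isotopy. A family whose twists are zero can be deformed equivariantly to a family of rigid diffeomorphisms, in such a way that rigid members stay rigid.
\end{lemma}

\begin{proof}
We use the rescaling proof of the uniqueness of tubular neighbourhoods, which is equivariant and works in families \cite[VI.2]{bredon}, together with isotopy extension.

The stabiliser of a vertex splits the tangent space into non-isomorphic absolutely irreducible summands, each containing a singular ray. The derivative preserves these rays, so it is a positive scalar on each summand. Such matrices form a convex set, so we can make the family the identity near the vertices.

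By linear interpolation, make the family the identity on each edge and a rotation on each circle. Now linearise in the normal directions. The normal derivative lies in the centraliser of a non-trivial rotation in $GL^+(2,\mathbb R)$, and this centraliser retracts to $SO(2)$. So we may assume that each normal disc is turned through an angle, which is zero modulo $2\pi$ near the ends of an edge. The twist is the winding number of this angle. If it is zero, the angle lifts to a real function. Deform this function linearly to zero on an edge, and to its mean value on a circle.
\end{proof}

The argument is local, so it applies equally to diffeomorphisms of the quotient orbifold.

\section{Reduction to local families}\label{sec:reduction}

\begin{definition}\textsl{Local family.}
A family of smooth actions is \textsl{$\eta$-local} if there is a compact set $Q$, invariant under every member, such that all the members agree near the closure of $M-Q$. We require $Q$ to have finitely many components, each of diameter less than $\eta$.
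\end{definition}

The theorems rest on the following four lemmas.

\begin{lemma}\label{lem:balls}
Let $\alpha\in\A$ and $\e>0$. There is $\rho>0$ with the following property. If $\beta\in\Sm$ is within $\rho$ of $\alpha$, and $Z$ is a compact set of diameter less than $\rho$, then the $\beta$-orbit of $Z$ lies in the interior of a $\beta$-invariant finite union of disjoint smooth balls, each of diameter less than $\e$.
\end{lemma}

\begin{lemma}\label{lem:contract}
Let $\beta\in\Sm$ be effective, and let $B$ be an invariant finite union of disjoint smooth balls. The space of smooth actions which agree with $\beta$ near $M-\Int B$ is weakly contractible.
\end{lemma}

\begin{lemma}\label{lem:local}
Let $\alpha\in\A$ be effective, and smooth away from its singular set. For every $k\geqslant0$ and $\eta>0$ there is $\delta>0$ such that every family $S^k\to\Sm$ within $\delta$ of $\alpha$ can be deformed to an $\eta$-local family, through smooth actions within $\eta$ of $\alpha$.
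\end{lemma}

\begin{lemma}\label{lem:linear}
The inclusion $\Hom(G,SO(4))\to\Hom(G,\Diff^+(S^3))$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (Q2), $\Sm$ is dense in $\A$. By Lemma \ref{lem:formal}, it is enough to show that $\Sm$ is locally connected in $\A$ at each action $\alpha$, which we may take to be effective. Let $Y$ be its singular set.

\step{1}{Make $\alpha$ smooth away from $Y$}
Give $(M-Y)/G$ a smooth structure, and lift it to $M-Y$. By (Q1) there is a diffeomorphism $f$ from the original structure on $M-Y$ to the new one, which moves each point $x$ by less than $\frac12d(x,Y)$. It extends by the identity to a homeomorphism of $M$, and $f^{-1}\alpha f$ is smooth on $M-Y$.

Conjugation is a continuous map $\Homeo(M)\times\A\to\A$, and $f$ is a limit of diffeomorphisms of $M$. Conjugating families by a diffeomorphism close enough to $f$ shows that local connectedness at $f^{-1}\alpha f$ implies local connectedness at $\alpha$. So we may assume that $\alpha$ is smooth on $M-Y$.

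\step{2}{Make the family local}
Given $\e$, take $\rho<\e/2$ from Lemma \ref{lem:balls}, for balls of diameter less than $\e/2$. Put $\eta=\rho/2$. By Lemma \ref{lem:local}, we need only contract an $\eta$-local family $S^k\to\Sm$ which is within $\eta$ of $\alpha$.

Let $\beta$ be the member at the base point, and let $Q_1,\dots,Q_n$ be the $\beta$-orbits of the components of $Q$. Let $X_i$ be the space of smooth actions which agree with $\beta$ near the closure of $M-Q_i$. Changes made on different $Q_i$ are independent, so $X=X_1\times\dots\times X_n$ is a space of smooth actions, and it contains our family. Every component of $Q$ has a frontier point, so all the actions in $X$ permute the components in the same way. They are therefore within $\eta$ of $\beta$, and within $\rho$ of $\alpha$.

\step{3}{Contract one piece at a time}
Consider a slice of $X$, in which the $i$th coordinate varies and the others are fixed. Apply Lemma \ref{lem:balls} to one action $\beta'$ in the slice and one component of $Q_i$, to obtain a union of balls $B$ with $Q_i\subset\Int B$. The slice lies in the space of smooth actions which agree with $\beta'$ near $M-\Int B$. This space is weakly contractible by Lemma \ref{lem:contract}. It lies within $\e/2$ of $\beta'$, and so within $\e$ of $\alpha$.

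If $k=0$, any two points of $X$ are joined by a chain of $n$ slices, and hence by a path of smooth actions within $\e$ of $\alpha$. If $k\geqslant1$, then $\pi_k(X,\beta)$ is generated by the homotopy groups of the $n$ slices through $\beta$. Each of these maps trivially to the space of smooth actions within $\e$ of $\alpha$, so the family contracts there.
\end{proof}

Theorem \ref{thm:sphere} follows from Theorem \ref{thm:main} and Lemma \ref{lem:linear}.

\begin{proof}[Proof of Corollary \ref{cor:three}]
A homeomorphism of period three preserves orientation, and the trivial action is isolated by Newman's theorem. So we need only list the elements of order three in $SO(4)$. Those without fixed points on $S^3$ are $-\frac12I+\frac{\sqrt3}{2}J$, where $J$ is an orthogonal complex structure, and these form $O(4)/U(2)=S^2\sqcup S^2$. The others correspond to oriented planes in $\mathbb R^4$, which form $S^2\times S^2$.
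\end{proof}

\section{Small sets lie in invariant balls}

\begin{proof}[Proof of Lemma \ref{lem:balls}]
Pick $x\in Z$, and let $U$ be the neighbourhood of radius $\e/(4|G|)$ of the $\alpha$-orbit of $x$. The components of $U$ have diameter less than $\e$. The $\beta$-orbit $Z'$ of $Z$ lies in the interiors of the balls of some radius $\rho'$ about the points $\alpha_gx$, where $\rho'\to0$ as $\rho\to0$, uniformly in $x$.

If two of these closed balls meet, discard one of them and treble all the radii. After fewer than $|G|$ repetitions we have disjoint balls whose interiors cover $Z'$. If $\rho$ is small enough, all their $\beta$-translates lie in $U$. Choose a compact $\beta$-invariant $3$-manifold $W\subset U-Z'$ containing their boundary spheres. Its components lie in coordinate balls, so (Q8) provides an invariant set of disjoint spheres $S_1,\dots,S_m$ generating $\pi_2$.

Each $z\in Z'$ is linked by one of the original spheres, and that sphere is homologous in its component of $W$ to a combination of the $S_j$. So some $S_j$ links $z$, which means that $z\in\Int R(S_j)$. The regions $R(S_j)$ are balls of diameter less than $\e$. They are permuted by $\beta$, and any two are nested or disjoint. The maximal ones are the balls we want.
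\end{proof}

\begin{corollary}\label{cor:nosmall}
If $\alpha$ is effective, there is $\rho>0$ such that no smooth action within $\rho$ of $\alpha$ has a component of its singular set of diameter less than $\rho$.
\end{corollary}

\begin{proof}
Such a component would lie in the interior of a ball which is equal to or disjoint from each of its translates. By (Q3) the singular set in this ball is a union of radii, so it is connected to the boundary.
\end{proof}

\section{Actions on a ball}

\begin{proof}[Proof of Lemma \ref{lem:contract}]
The weakly contractible group $\Diff_\bd(B)$ acts on the space in question by conjugation. By (Q4) it is enough to show that it acts transitively, with weakly contractible stabiliser.

Let $D$ be one of the balls, with stabiliser $H\subset G$, and let $\beta'$ be another action in the space. If $f\in\Diff_\bd(D)$ conjugates $\beta|_H$ to $\beta'|_H$, then it extends uniquely to a conjugacy on the orbit of $D$, given on $\beta_gD$ by $\beta'_gf\beta_g^{-1}$. The extension is the identity near the boundary. So we need only consider $H$ acting on $D$.

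\step{1}{Transitivity}
By (Q3) we may identify both $\beta|_H$ and $\beta'|_H$ with orthogonal actions on the unit ball. The identity of $\bd D$ becomes a diffeomorphism of $S^2$ conjugating one orthogonal action to the other. The invariant conformal structures on $S^2$ form a connected space. So by uniformisation this diffeomorphism is isotopic, through conjugacies, to a conformal map, and then by polar decomposition to an isometry. It therefore extends to a smooth conjugacy of the balls. This gives a conjugacy from $\beta|_H$ to $\beta'|_H$ which is the identity on $\bd D$. Uniqueness of invariant collars makes it the identity near $\bd D$.

\step{2}{The stabiliser}
We may assume that $D$ is the unit ball and $H\subset SO(3)$. If $H$ is trivial, use (Q6). Otherwise the singular set $\Sigma$ is a diameter if $H$ is cyclic, and a union of at least three radii if not. An equivariant $f\in\Diff_\bd(D)$ preserves each oriented edge $e$. We claim that its twists $n_e$ vanish.

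Let $V$ be the complement of a thin invariant regular neighbourhood of $\Sigma$. By the proof of Lemma \ref{lem:rigid}, we may assume that $f$ preserves $V$, and that on $\bd V$ it only twists the tube about each $e$ by $n_e$ full turns. The group $H_1(V)$ is generated by meridians $m_e\subset\bd D$, so $f$ acts trivially on it. In the cyclic case, $f$ changes a curve on $\bd V$ running once along the tube by $\pm n_em_e$, and $m_e$ has infinite order. In the other case, it changes a curve running in along $e$ and out along $e'$ by $\pm n_em_e\pm n_{e'}m_{e'}$, and any two meridians are independent. This proves the claim.

By Lemma \ref{lem:rigid}, any family in the stabiliser can be deformed to be the identity near $\Sigma$. It then descends to a family in $\Diff_\bd(V/H)$, for a thin enough neighbourhood. The quotient $V/H$ is the product of a planar surface with an interval, so it is a handlebody. The family contracts there by (Q6), and the contraction lifts to $D$.
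\end{proof}

\section{Localising a family}

This section proves Lemma \ref{lem:local}. Throughout, $\alpha$ is effective and is smooth away from its singular set $Y$, and $k$ is fixed.

\subsection{The free part}

\begin{lemma}\label{lem:extend}
Let $A$ be a compact subset of an open set $U\subset M$. For every $\e>0$ there is $\delta>0$ such that every family of smooth embeddings $\phi_s\colon U\to M$, $s\in S^k$, within $\delta$ of the inclusion agrees on $A$ with a family of diffeomorphisms of $M$ within $\e$ of the identity.
\end{lemma}

\begin{proof}
Enlarge $A$ to a compact smooth $3$-manifold, and put $W=M-\Int A$. By (Q5) there is a family of homeomorphisms $h_s$ within $\e/2$ of the identity which agree with $\phi_s$ near $A$. Triangulate $S^k$. Over each simplex, (Q1) and isotopy extension give a family of diffeomorphisms $f_s$ which agree with $\phi_s$ near $A$. Then $f_s^{-1}h_s$ is a family in $\Homeo_\bd(W)$.

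By (Q7), Lemma \ref{lem:formal}(1) applies to each of these finitely many families. Choose the tolerances starting from the top dimension. Then work up through the skeleta, to approximate $h_s$ within $\e/2$ by a family of diffeomorphisms which agree with $\phi_s$ near $A$.
\end{proof}

The next lemma is a smooth version of the local rigidity of free actions, compare \cite{edmonds}.

\begin{lemma}\label{lem:free}
Let $C\subset M-Y$ be compact and invariant. For every $\e>0$ there is $\delta>0$ such that every family $S^k\to\Sm$ within $\delta$ of $\alpha$ can be deformed, through smooth actions within $\e$ of $\alpha$, to a family which agrees with $\alpha$ on $C$.
\end{lemma}

\begin{proof}
Call $C$ \textsl{good} if the conclusion holds for some compact invariant neighbourhood of $C$. The empty set is good. It is enough to show that if $C$ is good, and $D\subset M-Y$ is a closed ball disjoint from its translates, then the union $C'$ of $C$ with the orbit of $D$ is good.

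We may assume that $\beta_s=\alpha$ on a fixed invariant open set $V\supset C$, and that $\beta_s$ is as close to $\alpha$ as we like. Let $D^+\supset D$ be an open ball whose closure is still disjoint from its translates. Define
\[ \phi_s=(\beta_s)_g\,\alpha_g^{-1}\quad\text{on }V\cup\alpha_gD^+. \]
Each of these maps is the identity on $V$, so together they define a map on the union of $V$ with the orbit of $D^+$. It is a local diffeomorphism close to the inclusion. It is injective on each $V\cup\alpha_gD^+$, and different translates of $D^+$ have disjoint images, so it is an embedding. It satisfies $\phi_s\alpha_g=(\beta_s)_g\phi_s$.

By Lemma \ref{lem:extend}, $\phi_s$ agrees on a fixed compact invariant neighbourhood $A$ of $C'$ with diffeomorphisms $h_s$ close to the identity. Then $h_s^{-1}\beta_sh_s=\alpha$ on $A$. By (Q7) the family $h_s$ can be deformed to the identity through diffeomorphisms close to the identity, and this gives the required deformation of $\beta_s$.
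\end{proof}

\subsection{A model wall}

\begin{definition}\textsl{Full.}
A $3$-dimensional submanifold $P\subset M$, not necessarily compact, is \textsl{full} if its components are small, and $R(S)\subset\Int P$ for every closed connected smooth surface $S\subset\Int P$.
\end{definition}

A full submanifold is irreducible. If a finite group acts smoothly on it, then every compact subset lies in a compact invariant full submanifold. To find one, take a compact invariant neighbourhood, and add those components of its complement in $M$ which lie in $\Int P$.

\begin{lemma}\label{lem:collar}
For every $\eta>0$ there are a compact invariant smooth $3$-manifold $N$ with $Y\subset\Int N$, and disjoint compact invariant sets $E_0,E_1\subset N$, such that
\begin{enumerate}
\item the components of $N-E_0$ and of $N-E_1$ have diameter less than $\eta$, and
\item $P=N-(E_0\cup E_1)$ is full.
\end{enumerate}
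\end{lemma}

\begin{proof}
The quotient map is locally injective on the set of points with a given stabiliser. So $Y/G$ is a countable union of compact sets of dimension at most one, and has dimension at most one. Cover it by finitely many open subsets of $M/G$, no three of which meet, whose preimages have components of diameter less than $\eta$. A partition of unity gives an invariant map from a neighbourhood of $Y$ to the nerve, which is a graph.

Choose $N$ inside this neighbourhood, as a sublevel set of a smooth invariant function vanishing near $Y$. Let $E_0\subset N$ be the preimage of the vertices, and $E_1\subset N$ the preimage of the midpoints of the edges. Then (1) holds. Enlarge each $E_i$ slightly, to the orbit of a finite union of compact connected sets. Now $M-\Int P$ has finitely many components. Among all triples satisfying (1), choose one for which this number is least.

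Suppose $S\subset\Int P$ is a closed connected surface with $R(S)\not\subset\Int P$. Add the translates of $R(S)$ to $N$, and delete them from $E_0$ and $E_1$. The boundaries of these translates lie in $\Int P$. So $N$ gains some of its complementary components, each $E_i$ stays compact, and $M-\Int P$ loses at least one component. Each new component of $N-E_i$ is an old component together with regions bounded by surfaces in it, so (1) still holds. This contradicts the choice of the triple.
\end{proof}

\begin{lemma}\label{lem:model}
There are a smooth action $\gamma$ on $P$ and a compact properly embedded $\gamma$-invariant surface $F\subset P$ such that
\begin{enumerate}
\item $\gamma=\alpha$ near $\bd N$, and for all $g$ and $x\in P$ the short geodesic from $\alpha_gx$ to $\gamma_gx$ lies in $P$,
\item $F$ divides $N$ into two invariant sides, one containing $E_0$ and the other $E_1$, and
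\item $F$ is incompressible in $P$ and has no closed components.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply (Q2) to $\Int P$, relative to its intersection with a closed invariant collar of $\bd N$ missing $Y$. Require that $d(\gamma_gx,\alpha_gx)$ is less than half the distance from $\alpha_gx$ to $M-\Int P$. This gives (1), and $\gamma$ extends by $\alpha$ to a continuous action on $N$. Invariance in (2) refers to this action.

Take a smooth function on $N$ which is $0$ near $E_0$ and $1$ near $E_1$, and average it over $\gamma$. A generic level set is a surface $F$ satisfying (2). If $F$ is not $\pi_1$-injective, apply (Q8) to a large compact invariant part of $P$ cut along $F$, and compress $F$ along an orbit of discs. This preserves (2), and reduces the sum of $(2-\chi)^2$ over the components. So we may assume that $F$ is $\pi_1$-injective.

A closed component $S$ bounds $R(S)\subset\Int P$, and this region contains only closed components of $F$. We may therefore delete all the closed components without losing (2).
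\end{proof}

\subsection{Invariant walls}

Give $F$ the transverse orientation pointing towards the side containing $E_1$.

\begin{definition}\textsl{Wall.}
Let $P'$ be an open subset of $P$ containing $F$. A \textsl{wall} in $P'$ is the image of a smooth proper embedding $F\to P'$ which is the inclusion near $\bd F$, and is homotopic to the inclusion in $P'$ relative to $\bd F$.
\end{definition}

\begin{proposition}\label{prop:walls}
Suppose that $P'$ is full, and that $\beta$ is a smooth orientation-preserving action on $P'$ which equals $\gamma$ near $\bd N$. Suppose also that
\begin{enumerate}
\item each $\beta_g|_F$ is homotopic to $\gamma_g|_F$ in $P'$ relative to $\bd F$, and
\item the singular set $\Sigma$ of $\beta$ has dimension at most one, and has no compact component.
\end{enumerate}
Then the space of $\beta$-invariant walls in $P'$ is weakly contractible.
\end{proposition}

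\begin{proof}
Every component of a wall reaches $\bd N$, where $\beta=\gamma$. So $\beta$ preserves the transverse orientation of any invariant wall. The stabiliser of a point of the wall therefore fixes a normal vector, which shows that the wall is transverse to $\Sigma$ and misses the vertices. The action is free near $\bd N$, so walls can be adjusted equivariantly there, and we need only keep track of their boundaries.

We shall often use the fact that a periodic map cannot take a set to a proper subset of itself.

\step{1}{There is an invariant wall}
Choose a compact invariant full submanifold containing $F$ and the homotopies in (1). Give it an invariant metric with strictly convex boundary. By (1) and (Q10), $\beta$ permutes the isotopy classes relative to the boundary of the components $F_i$ of $F$, in the same way as $\gamma$ permutes the components.

Let $F_i'$ be a least area representative of $F_i$, given by (Q9). Its images under the stabiliser of $F_i$ are least area representatives of the same class. Distinct ones have disjoint interiors, so they are parallel, and are linearly ordered by the transverse orientation. The stabiliser is finite and preserves this order, so it preserves $F_i'$.

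Choose $F_i'$ for one component in each orbit, and take all the translates. They are disjoint by (Q9), and their union is an invariant wall.

\step{2}{Any two invariant walls are equivariantly isotopic}
Let $F'$ and $F''$ be invariant walls. Perturb $F''$ equivariantly, fixing its boundary, so that the two walls meet $\Sigma$ in different points, and then so that they are transverse. They now meet in $\bd F$ and in finitely many interior circles. We reduce the number of interior circles by equivariant isotopies of $F'$.

Suppose an interior circle bounds a disc in one wall, and so in both. Choose such a disc $D''\subset F''$ which is innermost, and let $D'\subset F'$ be the disc with the same boundary. The sphere $D'\cup D''$ bounds a ball, whose interior misses $F'$ as $F'$ has no closed components. Distinct translates of either disc cannot be nested, so they are disjoint. It follows that distinct translates of the sphere are disjoint, and then that distinct translates of the ball are disjoint. By (Q10) we can push $F'$ equivariantly across these balls and slightly beyond, which removes circles.

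Now suppose that there are interior circles, and that all of them are essential. Take a component of $F''$ containing one. By (Q10) there is a product region between this component and the corresponding component of $F'$. Any piece of $F'$ or $F''$ inside the region is incompressible, and cuts off a smaller product region. An innermost region $R$ obtained in this way is the closure of a component of $P'-(F'\cup F'')$, and its edge contains an interior circle.

Each translate of $R$ lies on the same side of $F'$ as $R$ does, and on the same side of $F''$. So distinct translates cannot share a face or an edge, and are disjoint. By (Q10) we can again push $F'$ across them equivariantly, removing circles.

When no interior circles remain, corresponding components of $F'$ and $F''$ bound disjoint product regions. One more use of (Q10) moves $F'$ onto $F''$.

\step{3}{Spheres of invariant walls contract}
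Let $F_x$, $x\in S^j$, be a family of invariant walls, with $j\geqslant1$. By (2), the complement of the vertices in $\Sigma$ is a union of open intervals. Ordered configurations of points in an interval form a convex set, so a family of equivariant isotopies makes $F_x\cap\Sigma$ independent of $x$. Near each of these points, $F_x$ is the graph of an invariant function on a fixed normal disc. By linear interpolation we may assume that it coincides with this disc.

Choose a compact invariant full submanifold containing all the $F_x$. Remove from it an invariant regular neighbourhood of $\Sigma$ which is so thin that each $F_x$ meets it only in the fixed normal discs. Let $W$ be the quotient of what remains. This is a compact orientable $3$-manifold, and the $F_x$ descend to two-sided surfaces $\bar F_x\subset W$ with a common boundary and no closed components.

The manifold $W$ is irreducible. Indeed, a sphere in $W$ lifts to a sphere disjoint from its translates, and this bounds a ball which is also disjoint from its translates. The ball therefore misses $\Sigma$, and projects to a ball in $W$.

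The surface $\bar F_x$ is incompressible. Indeed, the boundary of a compressing disc lifts to a curve disjoint from its translates, which bounds a disc in $F_x$. This disc is also disjoint from its translates. So it misses $\Sigma$, and projects to a disc in $\bar F_x$.

By (Q6) the family $\bar F_x$ contracts, keeping a neighbourhood of the boundary fixed. Lift the contraction, and put back the normal discs.
\end{proof}

\subsection{Straightening a family along a wall}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Choose $\eta'<\eta$ less than the constant of Corollary \ref{cor:nosmall}. Choose it also so that conjugating an action within $\eta'$ of $\alpha$ by a homeomorphism within $\eta'$ of the identity gives an action within $\eta$ of $\alpha$. Take $N$, $E_0$, $E_1$ and $P$ from Lemma \ref{lem:collar} with this $\eta'$, and take $\gamma$ and $F$ from Lemma \ref{lem:model}.

Let $C$ be the union of $M-\Int N$ with a thin closed invariant collar of $\bd N$, missing $Y$, on which $\gamma=\alpha$. By Lemma \ref{lem:free} we may assume that our family $\beta_s$ agrees with $\alpha$ on $C$, and is within $\delta'$ of $\alpha$, where $\delta'<\eta'$ is as small as we please. In particular, every $\beta_s$ preserves $N$.

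Each of the remaining deformations will be conjugation by a family of isotopies with compact support in $\Int P$. Any composition of these moves points by less than $\eta'$, so all the actions which occur are within $\eta$ of $\alpha$.

\step{1}{Choose invariant walls continuously}
Put
\[ P_s=\bigcap_{g\in G}(\beta_s)_g(P). \]
This is an open $\beta_s$-invariant subset of $P$. It is full, because $(\beta_s)_gR(S)=R((\beta_s)_gS)$ for each closed connected surface $S$ in it.

A given compact subset of $P$ lies in every $P_s$ once $\delta'$ is small enough. Follow short geodesics from $(\beta_s)_g|_F$ to $\alpha_g|_F$, and from there to $\gamma_g|_F$. These homotopies are stationary on the collar, and for small $\delta'$ they lie in a fixed compact subset of $P$. So hypothesis (1) of Proposition \ref{prop:walls} holds in $P_s$. A compact component of the singular set in $P_s$ would be a component of the singular set of $\beta_s$ in $M$, of diameter less than $\eta'$. So hypothesis (2) holds, by Corollary \ref{cor:nosmall}.

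Let $\mathcal E$ be the space of pairs $(s,F')$, where $F'$ is a $\beta_s$-invariant wall in $P_s$. The projection $\mathcal E\to S^k$ has weakly contractible fibres, by Proposition \ref{prop:walls}. It is also a Serre microfibration, that is, it has the homotopy lifting property for discs over some initial interval of time. To see this, use (Q4) to realise a deformation of the actions by isotopies which are stationary on $C$, and carry the walls along. The results are invariant surfaces. For a short time they are still walls in the corresponding sets $P_s$, since $\{(s,y):y\in P_s\}$ is open in $S^k\times N$, and the surfaces and homotopies involved are compact.

A Serre microfibration with weakly contractible fibres is a Serre fibration \cite[Lemma 2.2]{weiss}, and so it has a section over $S^k$. This is a family $F_s$ of invariant walls.

\step{2}{Move the walls to $F$}
By (Q6) and (Q10), applied in compact full submanifolds of $P$, the space of all walls in $P$ is weakly contractible. (This is also Proposition \ref{prop:walls} for the trivial group.) So there is a family of isotopies of $P$, from the identity to diffeomorphisms $h_s$ with $h_s(F)=F_s$. The actions $\beta'_s=h_s^{-1}\beta_sh_s$ all preserve $F$.

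The components of $F$ are aspherical and $\pi_1$-injective, and have non-empty boundary. Hence two maps $F\to F$ which are homotopic in $P$ relative to $\bd F$ are homotopic in $F$ relative to $\bd F$. We use this twice.

First, $F_s$ has a parametrisation which is homotopic to the inclusion of $F$ in $P_s$. It differs from $h_s|_F$ by a map $F\to F$ which is homotopic to the identity in $P$, and so in $F$. Thus $h_s|_F$ is itself homotopic to the inclusion in $P_s$. It follows that $(\beta'_s)_g|_F$ is homotopic in $P$ to $(\beta_s)_g|_F$, and hence to $\gamma_g|_F$. So, secondly, $(\beta'_s)_g|_F$ is homotopic to $\gamma_g|_F$ in $F$, relative to $\bd F$.

\step{3}{Make the actions agree near $F$}
By (Q11), the family $\beta'_s|_F$ can be deformed to the constant family $\gamma|_F$. By (Q4) this deformation is induced by isotopies of $F$ which are stationary near $\bd F$. Extend them over a bicollar and conjugate. We may now assume that $\beta'_s=\gamma$ on $F$.

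Take a vector field near $F$ which is positively transverse to $F$ and tangent to $\bd N$. Average it over $\beta'_s$, and also over $\gamma$. The flows of the averages give bicollars of $F$, in which $\beta'_s$ and $\gamma$ respectively act as the product of $\gamma|_F$ with the identity. The two averages agree near $\bd N$. Linear interpolation between them gives an isotopy from one bicollar to the other, which fixes $F$ and is stationary near $\bd N$. Extend it to $P$ and conjugate once more. Now $\beta'_s=\gamma$ near $F$, for every $s$.

Let $Q$ be the complement in $N$ of a thin open invariant bicollar of $F$. All the actions agree near the closure of $M-Q$. Each of the finitely many components of $Q$ lies on one side of $F$, so it misses either $E_0$ or $E_1$, and has diameter less than $\eta'$. The family is therefore $\eta$-local.
\end{proof}

\section{Smooth families on the three-sphere}

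It remains to compare smooth actions with orthogonal ones. For free actions this is the generalised Smale conjecture, and on the level of components it is a theorem of Mecchia and Seppi. The rest follows from Hatcher's theorem for the complement of the singular set.

\begin{proof}[Proof of Lemma \ref{lem:linear}]\leavevmode

\step{1}{Reduce to the quotient orbifold}
Both spaces are disjoint unions of open conjugacy classes, under $O(4)$ and $\Diff(S^3)$ respectively. Every smooth class contains an orthogonal one by (Q3). It contains only one, by de Rham's theorem that smoothly conjugate orthogonal actions on a sphere are orthogonally conjugate \cite{derham}.

Each class is the base of a fibration whose total space is the conjugating group and whose fibre is a centraliser. By (Q6), it is enough to show that the centralisers of a finite subgroup $G\subset SO(4)$ in $O(4)$ and in $\Diff(S^3)$ are weakly equivalent under inclusion. Each centraliser is the kernel of a locally constant map from the normaliser to $\mathrm{Aut}(G)$. Dividing the normalisers by $G$ gives the groups $\Isom(\mathcal O)$ and $\Diff(\mathcal O)$ of the orbifold $\mathcal O=S^3/G$. So it is enough to show that
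\[ \Isom(\mathcal O)\longrightarrow\Diff(\mathcal O) \]
is a weak homotopy equivalence.

If $G$ acts freely, this is proved in \cite{bk,hatcher83,hkmr}. For every $G\subset SO(4)$ the map is a bijection on $\pi_0$ \cite{mecchia}. So assume that the singular set $\Sigma\subset\mathcal O$ is non-empty, and let $I\subset\mathcal D$ be the identity components.

\step{2}{Restrict to the singular set}
Let $E$ be the complement of a regular neighbourhood of $\Sigma$. We check that $E$ is irreducible. A sphere in $E$ lifts to disjoint spheres in $S^3$, and $G$ acts on the dual tree, freely on the unoriented edges. So $G$ fixes a vertex, and no non-trivial element fixes any other. The lifts bound disjoint balls on the sides away from this vertex. These balls are permuted freely, and project to a ball in $E$.

Let $\Sigma_1,\dots,\Sigma_c$ be the components of $\Sigma$ which are circles. The identity component $T_i$ of the isometry group of the tube about $\Sigma_i$ is a $2$-torus. It acts simply transitively on the boundary of the tube, and we identify the two.

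Elements of $\mathcal D$ have zero twists. By Lemma \ref{lem:rigid}, $\mathcal D$ is weakly equivalent to its subgroup of rigid elements. This subgroup fibres over $T_1\times\dots\times T_c$, and the fibre is weakly equivalent to a union of components of $\Diff_\bd(E)$. By (Q6), $\pi_j\mathcal D=0$ for $j\geqslant2$, and
\[ \pi_1\mathcal D\longrightarrow\pi_1T_1\times\dots\times\pi_1T_c \]
is injective.

If $\Sigma$ has a vertex, then $I$ fixes it and the edges at it, so $I$ is trivial. Otherwise $I$ is a subtorus of $T_1$. In both cases $I$ is aspherical, and $\pi_1I\to\pi_1\mathcal D$ is injective. It remains to show that this map is onto.

\step{3}{The group $\pi_1\mathcal D$ is generated by circle actions}
Let $\ell\in\pi_1\mathcal D$ be non-trivial, with image $(\ell_1,\dots,\ell_c)$. If $E$ is a solid torus, then the action of $T_1$ extends over $\mathcal O$, and $\ell$ is represented by a homomorphism $S^1\to T_1$.

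Otherwise each $T_i$ is incompressible in $E$. Represent $\ell$ by a loop of diffeomorphisms preserving $E$. The track of a base point is a central element $z\in\pi_1E$, and $z$ is the image of each $\ell_i$. So $z$ is non-trivial. By Waldhausen \cite{waldcentre}, a compact orientable irreducible $3$-manifold with non-empty boundary whose fundamental group has non-trivial centre is Seifert fibred by the orbits of a circle action. The base group is a free product of cyclic groups. It has trivial centre unless $E$ is a solid torus or $T^2\times[0,1]$, and in the latter case the slope of the fibres is arbitrary. So we may take $z$ to be the $n$th power of a regular orbit.

All the components of $\bd E$ are now tori, so the circle action extends over $\mathcal O$. It defines a class $\ell'\in\pi_1\mathcal D$. Incompressibility gives $\ell_i=n\ell'_i$ for every $i$, so $\ell=n\ell'$.

\step{4}{Circle actions are conjugate to isometric ones}
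A non-trivial circle action on $\mathcal O$ lifts to an effective action of a circle $T$ on $S^3$ which commutes with $G$. The action of $T$ alone is conjugate to an orthogonal one \cite{raymond}. We check that the same is true of the group $GT$.

If $T$ acts freely, then $S^3\to S^3/T$ is the Hopf bundle. Choose a $G$-invariant round metric on the base. The connections whose curvature is a constant multiple of the area form make up a non-empty affine space, so one of them is $G$-invariant. With a suitable fibre length, these choices determine a $GT$-invariant round metric on $S^3$.

If $T$ does not act freely, the points with largest stabiliser in $T$ form an unknotted circle, which is invariant under $GT$. The complement of an invariant tube is a solid torus, whose quotient by $T$ is a disc with at most one cone point. The group $G$ acts on this disc by rotations, so the solid torus is also a tube about an invariant circle. On each tube $GT$ acts by rotations of the two factors, so the action is the join of two actions on circles, and is orthogonal.

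By de Rham's theorem we may choose the conjugacy to commute with $G$. So our circle action is conjugate in $\Diff(\mathcal O)$ to an isometric one. The conjugating map is isotopic to an isometry, by \cite{mecchia}. The class of the circle action therefore comes from $\pi_1I$, and by Step 3 the map $\pi_1I\to\pi_1\mathcal D$ is onto.
\end{proof}

All four lemmas of Section \ref{sec:reduction} are now proved, and with them Theorems \ref{thm:sphere} and \ref{thm:main}.

\end{document}
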